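# A Sketch of Almost Linear Size for Tree Edit Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tree edit distance of two ordered labeled forests is the number of node insertions, deletions and relabelings needed to turn one into the other. We give a randomized sketch of $k\cdot 2^{O(\sqrt{\log n\log\log n})}$ bits for forests with at most $n$ nodes. From the sketches of two forests and the shared randomness, one can compute their exact distance and an optimal edit script, or correctly report that the distance exceeds $k$. Both algorithms take polynomial time. The size is optimal up to the factor $n^{o(1)}$, and it matches the bound of Koucký and Saks (STOC 2024) for the special case of strings. The construction also embeds tree edit distance into $\ell_1$ with distortion $2^{O(\sqrt{\log n\log\log n})}$.

## 1 Introduction

The *tree edit distance* $\mathrm{ted}(F,G)$ of ordered labeled forests is the least number of node insertions, deletions and relabelings that transform $F$ into $G$. The children of a deleted node take its place. The distance is computable in polynomial time [Tai79, ZS89], and in time $\widetilde O(n+k^6)$ when it is at most $k$ [DGH+22, DGH+23, KSh25]. Hu, Kociumaka, Nogler and Saha [HKNS26] recently gave an $n^{o(1)}$-approximation in linear time, as well as sublinear and dynamic algorithms. All of these algorithms access both forests.

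In a *sketching scheme*, each forest is compressed separately using public randomness. A recovery algorithm sees the two sketches but neither forest. It must output the distance if it is at most $k$, and LARGE otherwise.

For strings, which are forests of isolated nodes, this problem has a long history. Belazzougui and Zhang [BZ16] achieved size $\widetilde O(k^8)$. Jin, Nelson and Wu [JNW21] achieved $\widetilde O(k^3)$ and gave the lower bound $\Omega(k)$. Size $\widetilde O(k^2)$ was obtained in [KPS21, BK23], and Koucký and Saks [KS24] reached $k\cdot2^{O(\sqrt{\log n\log\log n})}$.

These results do not carry over by writing a forest as a string of parentheses, because a string alignment may send the two parentheses of a node to different nodes. We know of no published exact sketch for tree edit distance of size $\mathrm{poly}(k)\,n^{o(1)}$. Our main result gives one with almost linear dependence on $k$.

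**Theorem 1.1 (Sketch for tree edit distance).** *There is a public-coin sketching scheme of size $k\cdot2^{O(\sqrt{\log n\log\log n})}$ for ordered forests with at most $n$ nodes and labels from an alphabet of polynomial size. For any $F,G$, with probability at least $1-1/n$, the recovery algorithm outputs $\mathrm{ted}(F,G)$ and an optimal edit script if $\mathrm{ted}(F,G)\le k$, and LARGE otherwise. Both algorithms run in time $n^{O(1)}$.*

We have not optimized the running time or the length of the public random string, which is polynomial.

The sketch of [KS24] relies on the Ostrovsky–Rabani embedding of string edit distance into $\ell_1$ [OR07]. For trees, Garofalakis and Kumar [GK03] embed a different metric, which allows subtree moves. The reductions of tree edit distance to string edit distance in [AFT10, DGH+25] lose polynomial factors. We therefore construct the embedding as well.

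**Theorem 1.2.** *Tree edit distance on ordered forests with at most $n$ nodes, over an alphabet of polynomial size, embeds into $\ell_1$ with distortion $2^{O(\sqrt{\log n\log\log n})}$.*

A recent preprint [OAI26] gives a lower bound of the same form for binary strings. Given that bound, Theorem 1.2 is tight up to the constant in the exponent. Our proofs do not use it.

## 2 Our technique

We build on the two ideas of Koucký and Saks [KS24]. The first is to store grammar rules at every scale and *watermark* them with a threshold fingerprint. The rules then cancel where the inputs are close and can be read where they are far apart. The second is *hierarchical mismatch recovery*: every part of the input gets a capacity, so that a badly aligned part cannot flood the sketch.

*Windows and ribbons.* We cut the parenthesis string into blocks. As in [OR07], a block is represented by a randomly shifted window around it. Nodes joining two given blocks are nested, and we represent them by a *ribbon*, a pair of intervals that must be aligned together. Ribbons are the contexts of [DGH+22, DGH+23], and [HKNS26] also recurses on pairs of intervals. Here the two forests must choose their pieces independently. A sparse ribbon moves a long way when one node is inserted, so we limit its influence by a capacity.

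*Forced edits.* For strings, an edit is found because the substrings around it are far apart. This fails for trees. Edits on the left of a long path can make it optimal to shift the nodes of the path. That shift forces edits on the right, in places where the two forests look identical. These places may be scattered among huge subtrees, and the forced edits may in turn force others inside those subtrees.

*Filters.* We give each piece a sequence of *filters*. A filter keeps only the positions where shifting a path would be expensive relative to the local description length. The sketch stores the rules of the surviving positions near the boundaries of the decomposition. Filters are defined from one forest alone, and a single edit changes them very little.

*An exchange argument.* To show that this suffices, we follow an edit to its cause. Either the cause is visible in a watermark, or it is a larger misalignment higher in the recursion. In the second case we apply one more filter and continue. The argument uses an exchange lemma that loses nothing at the boundary of a piece. It also uses the observation of [KPS21, CKW23] that a string is compressible wherever two cheap alignments disagree.

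## 3 Preliminaries

### 3.1 Parameters

We assume that $n$ is a sufficiently large power of two and that the forests are nonempty. Let $\ell=\Theta(\log^7n)$ and $b=2^{\Theta(\sqrt{\log n\log\log n})}$ be powers of two, and let $H$ be least with $b^H\ge2n$. Choose the constant in $b$ so that $b\ge \ell^{4H+10}$. Put
$$\lambda=b^4,\qquad \beta=b^7,\qquad L_m=\ell^{4m+3}.$$
Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. "With high probability" (w.h.p.) means failure probability $n^{-c}$ for as large a constant $c$ as needed. Uniform real numbers are discretized to this precision.

Vectors have polynomial dimension over a prime field of sufficiently large polynomial size, and $\mathrm{wt}$ is the Hamming weight. We write $\mathrm{cl}(t)=\min(1,\max(0,t))$.

### 3.2 Forests and alignments

We write $F$ and $G$ as balanced strings $X$ and $Y$ of labeled parentheses, called *symbols*. In any string of parentheses, a matching pair is a *node* and its two positions are *mates*. A parenthesis without a mate is a *singleton*. The *gap* $y$ lies between positions $y$ and $y+1$. The interval with end positions $x,y$ is $\langle x,y\rangle$, and $\partial J$ denotes the two end gaps of an interval $J$.

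An *alignment* is an increasing partial map from positions of $X$ to positions of $Y$ that maps whole nodes to whole nodes. Its cost is the number of unmatched nodes in both strings plus the number of matched pairs with different labels. The minimum cost is $\mathrm{ted}(F,G)$ [Tai79]. A minimum-cost alignment can be found in polynomial time for arbitrary nonnegative deletion, insertion and matching costs [ZS89].

A *self-map* of an interval $J$ is an increasing partial map $\sigma:J\to J$ that preserves symbols. Its *defect* is the number of positions outside its domain. No position moves by more than the defect. Each maximal interval without fixed points is mapped into itself, so it has positive defect of its own.

### 3.3 Locally consistent parsing

We use a randomized form of recompression [Jeż16]; see [CM02, BK23] for related parsings. At level 0 every symbol is a *phrase*. An odd round merges each maximal run of phrases with the same name. An even round colors names left or right at random and merges each adjacent left–right pair. A merged phrase is named by an $O(\log n)$-bit hash of its children's names and the run length. Two rounds remove a quarter of the boundaries in expectation, so w.h.p. one phrase remains after $t_0=O(\log n)$ rounds. We always run exactly $t_0$ rounds.

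The *rule* of a merged phrase lists its name, its children's names and the run length. It also gives each child's length and numbers of closing and opening singletons. A rule has $O(\log n)$ bits.

Let $R=2t_0+2$. The first position of each level-$j$ phrase carries a *level-$j$ record*, consisting of the rules of that phrase and of the $R$ level-$j$ phrases on each side. Each position also carries a *rank*, which is $\lfloor\log_2\rfloor$ of the distance to its mate in the whole forest. Substrings inherit these annotations.

For $y$ in an interval $J$, let $\Gamma_J(y)$ be the union over $j$ of the last level-$j$ record carried by a position of $J$ at or before $y$. It has $O(\log^2n)$ rules. For an interval $J$ of $X$, put $\gamma(J)=|\bigcup_{y\in J}\Gamma_X(y)|$. We use the same notation for other parsed strings.

**Lemma 3.1.** *Let $I,I'$ be equal substrings of two strings parsed with the same randomness.*

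1. *Corresponding positions carry the same records, with $O(\log^2n)$ exceptions.*
2. *A level-$j$ phrase lying in $I$ together with $R$ level-$j$ phrases on each side is also a phrase in $I'$, with the same name. No margin is needed at an end where both substrings reach the end of their strings.*

*Proof.* We claim that at level $j$ the substrings share a range of consecutive boundaries, with equal names between them, and that each has at most $j$ further boundaries on either side. If the range is empty, each has at most $2j$ boundaries in total. Whether a boundary survives a round depends only on its two adjacent names. So the surviving interior boundaries of the range form the next range, and at most one more boundary is lost at each end. A common end of the strings is never lost. Both statements follow. ∎

**Lemma 3.2.** *If $J$ has a self-map with no fixed point and defect $u$, then $\gamma(J)\le\ell u$. Also, if $J$ occurs as a substring of another parsed string, then all but $\ell$ of the rules counted by $\gamma(J)$ occur in that string's records.*

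*Proof.* The domain splits into $O(u)$ intervals on which the map is a translation. By Lemma 3.1, all but $O(u\log^2n)$ positions carry the same records as their images. Every orbit is strictly monotone, so it reaches one of these exceptional positions. Hence $O(u\log^4n)$ rules are carried inside $J$. Records to the left of $J$ contribute $O(\log^2n)$ more. The second statement follows directly from Lemma 3.1. ∎

## 4 Three auxiliary procedures

The first procedure is the sampling fingerprint of [KOR00].

**Lemma 4.1 (Threshold fingerprint).** *There is a random $O(\log n)$-bit function $\mathrm{fp}_t$ with $\Pr[\mathrm{fp}_t(v)\ne\mathrm{fp}_t(v')]=O(\log n)\,\mathrm{wt}(v-v')/t$. If $\mathrm{wt}(v-v')\ge t$, the fingerprints differ w.h.p.*

*Proof.* Sample each coordinate with probability $\min(1,O(\log n)/t)$ and hash the sampled entries. ∎

The second is a superposition sketch [PL07, KS24]. Nesting it gives our form of hierarchical mismatch recovery.

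**Lemma 4.2 (Capped recovery).** *There is a random linear map $C_K$ with $O(K\log n)$ outputs such that every $u$ satisfies $\mathrm{wt}(C_Ku)=O(\log n)\min(\mathrm{wt}(u),K)$. For each $u$, w.h.p.,*
$$\mathrm{wt}(C_Ku)\ge\log n\cdot\min(\mathrm{wt}(u),K),$$
*and if $\mathrm{wt}(u)\le K$ then $u$ can be computed efficiently from $C_Ku$.*

*Proof.* Hash the coordinates into $8K$ buckets in each of $O(\log n)$ independent tables. A bucket stores $\sum u_i$, $\sum iu_i$ and $\sum\alpha^iu_i$ for a random $\alpha$. W.h.p. every bucket containing a nonzero entry is nonzero, and the third sum identifies the buckets containing exactly one.

Fix $\min(\mathrm{wt}(u),K)$ nonzero entries. In one table, each avoids the others with probability at least $7/8$, so at least half do with probability at least $3/4$. A Chernoff bound over the tables gives both claims. ∎

The third combines correlated sampling [Bro97, KT02, Cha02] with a random hierarchy of Hamming space, as in [AIK08]. Let $d_K(v,v')=\min(\mathrm{wt}(v-v'),K)$, where $K$ is a power of two.

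**Lemma 4.3 (Consistent selection).** *There is a public-coin rule that selects an entry from a polynomially long list of vectors and has the following property. Suppose uniform entries of two equally long lists can be coupled at expected $d_K$-distance $\varrho$. Then the selected entries have expected $d_K$-distance $O(\log^2n)\varrho+n^{-c}$.*

*Proof.* Start with the whole list. For $t=K,K/2,\dots,1$, split the current group by $\mathrm{fp}_t$. A subgroup with fingerprint $a$ and size $s$ receives tokens $(a,1),\dots,(a,s)$. Keep the subgroup whose token comes first in a fresh public random order. At the end, take any remaining entry. Each group is reached with probability proportional to its size.

If the two runs have agreed so far and hold token sets $T,T'$, they now diverge with probability at most $|T\triangle T'|/|T|$. Sum over histories. The probability of first diverging at $t$ is at most twice the probability that the coupled entries have different fingerprints at some scale at least $t$. This is $O(\log n)\varrho/t$.

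On first diverging at $t$, the selected entries are w.h.p. within $d_K$-distance $2t$. If the runs never diverge, the entries are equal w.h.p. Summing over $t$ proves the lemma. ∎

## 5 Sketch-and-recover scheme for tree edit distance

### 5.1 Pieces and slots

A *piece* of height $h$ is a pair of annotated strings, its *sides*, of total length at most $3b^h$. The second side may be empty. Mates are determined in the concatenation, and an interval always lies within one side. We write $\Gamma_Q(y)$ for $\Gamma_S(y)$, where $S$ is the side of $Q$ containing $y$. The string $X$ is a piece of height $H$.

Cut each side into *blocks* of length $b^{h-1}$, or length 1 when $h=0$. The last block may be shorter. The first and last positions of a block are *block ends*.

A *bridge* is a node whose parentheses lie in different blocks. A *class* consists of the bridges with a given pair of blocks and a given rank at the opening parenthesis. The bridges of a class are nested. The *depth* of a bridge is its index counted from the nearer end of its class, starting at 1. The *$t$-core* of a class is the pair of intervals spanned by the opening parentheses and by the closing parentheses of its bridges of depth at least $t$.

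A piece of height $h\ge1$ has the following *slots*. Each slot has a capacity and a list of candidate pieces of height $h-1$.

- **Window slots.** There is one for each side and each block number $a\le 3b$. With $m=b^{h-1}$, its candidates are the substrings $(s,t]$ with $(a-2)m\le s<(a-1)m$ and $am<t\le(a+1)m$, clipped to the side. The capacity is $4\beta b^h$. The slot is always active.
- **Ribbon slots.** There is one for each possible class and each power of two $\tau\le4b^h$. It is active if the class has at least $\theta\tau$ bridges, where $\theta\in[2,3]$ is public and uniform. A candidate is given by one of the $\tau$ outermost and one of the $\tau$ innermost bridges. Its first side runs between their opening parentheses and its second between their closing parentheses, inclusive. The capacity is $\beta\tau$.

There are $O(b^2\log^2n)$ slots. A ribbon contains the $\tau$-core of its class and has no singletons.

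The *pieces of $X$* are $X$ and, recursively, all candidates. Each is a pair of intervals of $X$, so there are polynomially many. In a ribbon of $X$, the nodes joining the two sides form its *spine*. If the class has rank $r$, then all spine nodes have rank $r$, all other nodes have smaller rank, and the sides are at least $2^r$ apart.

### 5.2 Filters and payloads

Fix a piece $Q$. For a nonnegative function $\omega$ on its positions, define
$$\|\omega\|=\sum_{\rho}\max\{\omega(y):\rho\in\Gamma_Q(y)\},\qquad \delta_\omega(J)=\sum_\rho\max\{\omega(y):y\in J,\ \rho\in\Gamma_J(y)\},$$
where $\rho$ ranges over rules and an empty maximum is 0. The first quantity is monotone and subadditive. The second depends only on data inside $J$. If $\omega\le1$, then $\delta_\omega(J)\le\|\omega1_J\|\le\delta_\omega(J)+\ell$.

Given a function $\mu$ on intervals and numbers $d$ and $z\ge\ell$, the *$(\mu,d,z)$-refinement* of $\omega$ is $\omega'=\omega g$, where
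$$g(y)=\max_{J\ni y}\ \mathrm{cl}\Big(\min\Big\{\frac{2\mu(J)}d-1,\ 2-\frac{\delta_\omega(J)}z\Big\}\Big).$$
For $\omega\le 1$ it has two immediate properties.

- **(F1)** If $\omega(y)=1$ and some $J\ni y$ has $\mu(J)\ge d$ and $\delta_\omega(J)\le z$, then $\omega'(y)=1$.
- **(F2)** If $\omega'(y)>0$, then some $J\ni y$ has $\mu(J)>d/2$ and $\|\omega1_J\|\le3z$.

An *$r$-position* is a position of rank $r$ that has a mate in $Q$. The *shifting cost* $\kappa_{r,f}(J)$ is the minimum of
$$\mathrm{defect}(\sigma)+\sum_{r\text{-positions }y\in\mathrm{dom}\,\sigma}\mathrm{cl}\Big(2-\frac{|\mathrm{mate}(y)-\mathrm{mate}(\sigma y)|}{f}\Big)$$
over self-maps $\sigma$ of $J$ for which $y$ is an $r$-position exactly when $\sigma y$ is. The terms of the sum are *penalties*. The usual dynamic program for string alignment computes this minimum.

The *filter* of order 0 is $\omega\equiv1$, with radius $z_0=0$. For $m<H$, a filter of order $m+1$ is a $(\kappa_{r,f},d,z)$-refinement of a filter of order $m$, and its radius is $z_{m+1}=z$. Here $f,d,z$ are powers of two with
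$$\tfrac12\le f\le 4n,\qquad 1\le d\le2n,\qquad \max(z_m,L_m)\le z\le16\ell^3L_m\,d.$$
We identify a filter with its parameter sequence, so that it is defined in every piece. There are at most $\ell^H\le b$ filters.

For a power of two $\tau$, a *fence position* is a parenthesis of a bridge of depth at most $4\tau$. Let $\mu_\tau(J)$ be the number of fence positions in $J$, plus $\tau$ if $J$ contains a block end.

Take the $(\mu_\tau,d,bd)$-refinement $\omega'$ of every filter, for every power of two $d\le 2(n+\tau)$ such that $bd$ is at least the filter's radius. Let $\pi_\tau(\rho)$ be the maximum of $\omega'(y)$ over these refinements and all $y$ with $\rho\in\Gamma_Q(y)$. The *payload* is
$$\mathrm{Pay}_\tau(Q)=\{\rho:\pi_\tau(\rho)\ge\theta'\},$$
where $\theta'\in(0,1]$ is public and uniform.

### 5.3 The sketching algorithm

Each use of randomness below is independent of the others, and is shared by all pieces of the same height.

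**ENCODE$(Q)$**, for a piece of height $h$, returns a vector $\Phi(Q)$.

1. For each candidate $P$ of each active slot, form a vector. It consists of $\Phi(P)$ and the offsets of the sides of $P$ within the sides of $Q$. The offsets are written in unary, with each bit repeated $\beta\lambda$ times.
2. In each active slot, of capacity $K$, select a vector $v$ by Lemma 4.3. The *slot vector* is $C_Kv$ followed by $K\log n$ ones. An inactive slot has the zero vector.
3. Let $\Psi(Q)$ consist of the slot vectors, the side lengths in unary with each bit repeated $\beta$ times, and $\beta\lambda$ copies of a Karp–Rabin fingerprint of $Q$.
4. Let $\Phi(Q)$ be $\Psi(Q)$ followed by the indicator vector of the triples
$$\big(\tau,\ \mathrm{fp}_{\beta\tau/2}(\Psi(Q)),\ \rho\big),\qquad \rho\in\mathrm{Pay}_\tau(Q),$$
for all powers of two $\tau\le2\dim\Psi$.

One copy of the sketch consists of $C_{K_0}\Phi(X)$ and the name and length of the root phrase of $X$. The capacity $K_0=kb^{O(1)}$ is fixed in Section 6.4. Memoizing over the pieces of $X$ gives polynomial running time.

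### 5.4 The recovery algorithm

For two pieces, a slot of capacity $K$ is *good* if their slot vectors differ in fewer than $K\log n$ coordinates.

**RECOVER** proceeds as follows.

1. If the root names agree, output 0. If the compressed vectors differ in at least $K_0\log n$ coordinates, output LARGE. Otherwise decode $\Phi(X)-\Phi(Y)$.
2. Given a difference $\Phi(Q)-\Phi(Q')$, *collect* the rule in every nonzero payload coordinate. Decode every good slot by Lemma 4.2 and recurse on it.
3. Expand the two roots using the collected rules. Call the phrases that cannot be expanded *opaque*.
4. Replace each opaque phrase by its closing singletons, one leaf, and its opening singletons. Mark these parentheses with the phrase's name and their indices in the replacement.
5. Among alignments that match every marked parenthesis to one with the same mark, find one of minimum cost. Nodes with a marked parenthesis cost nothing. Output the cost and the edits if the cost is at most $k$, and LARGE otherwise.

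Step 2 visits at most $b^{3H}=n^{O(1)}$ slots. Step 5 is a tree edit distance computation with costs $0,1,\infty$.

## 6 Analysis of the sketch-and-recover scheme

### 6.1 Normal executions

An execution is *normal* if the following hold for all pieces of $X$ and $Y$: both parsings end in one phrase, names and Karp–Rabin fingerprints have no collisions, and the high-probability conclusions of Lemmas 4.1 and 4.2 hold in steps 2 and 4 of ENCODE and at the top level. These are polynomially many events, so an execution is normal w.h.p.

In a normal execution every collected rule is correct. A good slot is active in both pieces or in neither. If it is active, its selected vectors differ in some number $t<K$ of coordinates, and its slot vectors differ in at least $t\log n$.

### 6.2 The effect of one edit

Two pieces are *neighbors* if they differ by the insertion of one node, the insertion of one singleton, or a change of label or annotation at one position. The positions involved are *edited*.

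Between neighbors, each class changes by $O(1)$ bridges, because block boundaries move by at most two positions. One tree edit changes $O(\log^2n)$ annotations: Lemma 3.1 handles records, and only $O(1)$ ancestors cross each rank threshold. Thus $X$ and $Y$ are joined by $O(\log^2n)\,\mathrm{ted}(F,G)$ steps between neighbors. Performing deletions first keeps the lengths at most $2n$.

**Lemma 6.1.** *Every piece satisfies $\sum_\rho\pi_\tau(\rho)\le b^6\tau$. For neighbors $Q,\tilde Q$ we have $\sum_\rho|\pi_\tau(\rho)-\tilde\pi_\tau(\rho)|\le b^6$.*

*Proof.* Fix a filter and $d$. Cover the support of the final refinement by intervals as in (F2). A minimal subcover covers each position at most twice, so it has $O(b^3\tau/d)$ intervals. Hence the refinement has norm $O(b^4\tau)$. Summing over filters and $d$ proves the first claim.

For the second claim, let $Q$ be the longer piece and identify the unedited positions. The sets $\Gamma_J(y)$ in the two pieces differ only within a fixed set of $\ell$ rules, and they agree if $J$ has no edited position. At an additive cost of $O(\ell)$, we may therefore use the norm of $Q$ and ignore the values at edited positions.

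For each $\mu$ that we use, there is a fixed nonnegative weight $\nu$ on positions such that passing to the other piece lowers $\mu(J)$ by at most $\sum_{y\in J}\nu(y)$.

- For $\kappa_{r,f}$, the total weight is $O(1)$. Transfer an optimal self-map, dropping the pairs that use an edited position. A penalty changes only if the two mates straddle an edit and are within $2f+2$ of it. This affects $O(f+1)$ positions, each by $O(1/f)$.
- For $\mu_\tau$, the total weight is $O(b^3)$, since each class changes by $O(1)$ fence positions. If $J$ contains a block end, we extend it by two positions on each side to retain a block end. This adds $O(\ell)$ to $\delta_\omega$.

Let $\omega,\tilde\omega$ be the two versions of a filter of order $m$, and let $\bar\omega=\max(\omega,\tilde\omega)$. We show by induction that there are functions $e_a\ge0$, supported on intervals $I_a$, with
$$|\omega-\tilde\omega|\le\sum_ae_a,\qquad\sum_a\|e_a\|\le L_m,\qquad\|\bar\omega1_{I_a}\|\le10mz_m.$$
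For $m=0$ no functions are needed.

Consider a refinement with parameters $d,z$. Give each $I_a$ the coefficient $\alpha_a=\|e_a\|$. Add one-position intervals with the following coefficients: $O(\ell)$ at each edited position, $2z\nu(y)/d$ at each position $y$, and, in the final refinement, $O(\ell)$ at each block end of either piece. When an interval $J$ is transferred to the other piece, its score in the definition of $g$ drops by at most
$$\frac1z\sum_{a:\,I_a\cap J\ne\emptyset}\alpha_a.$$

Call $J$ *light* if $\|\bar\omega1_J\|\le4z$. An interval with positive score in either piece is light, since $z\ge L_m\ge\ell^3$. Let $I_a^+$ be the union of $I_a$ and all light intervals meeting it. It is covered by $I_a$ and two light intervals, so $\|\bar\omega1_{I_a^+}\|\le10(m+1)z$. Moreover,
$$|\omega'-\tilde\omega'|\le\sum_ae_a+\sum_a\frac{\alpha_a}z\,\bar\omega1_{I_a^+}.$$
The norms on the right sum to $O(m+1)\sum_a\alpha_a$. For a filter step this is $O(H\ell^3L_m)\le L_{m+1}$, which completes the induction. For the final refinement it is $O(Hb^4)$. Summing over filters and $d$ proves the claim. ∎

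**Lemma 6.2.** *Neighbors of height at most $H$ satisfy $\mathbb E\,\mathrm{wt}(\Phi(Q)-\Phi(\tilde Q))\le b^{O(1)}$.*

*Proof.* Let $D_h$ be the maximum of this expectation at height $h$, with $D_{-1}=0$.

A ribbon slot changes its activity with probability $O(1/\tau)$, at cost $O(\beta\tau\log n)$. In a slot active for both pieces, couple candidates that have corresponding ends. The coupling fails with probability $O(1/\tau)$ for ribbons and $O(b^{1-h})$ for windows. Failure therefore contributes $O(\beta b)$ to the expected capped distance. On success, the offsets differ by at most two and the candidates are equal or neighbors.

The candidates can be unequal in only $O(\log^2n)$ slots. A position lies in candidates of $O(1)$ window slots. For each rank, it lies in ribbons of at most one class. Indeed, if two ribbons overlap, one contains a parenthesis of a bridge defining the other. It then contains the whole bridge, so the two have the same pair of blocks.

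Lemmas 4.2 and 4.3 now give
$$\mathbb E\,\mathrm{wt}(\Psi(Q)-\Psi(\tilde Q))\le O(\log^5n)D_{h-1}+b^{O(1)}.$$
If the vectors $\Psi$ differ in $W$ coordinates, the watermark for $\tau$ changes with probability $O(W\log n/(\beta\tau))$. By Lemma 6.1, a change costs at most $2b^6\tau$ in expectation. Over all $\tau$ this is at most $W$. Payloads whose watermarks do not change contribute $O(b^6\log n)$.

Thus $D_h\le\ell D_{h-1}+b^{O(1)}$, and $\ell^H\le b$. ∎

### 6.3 From vectors to alignments

For pieces $Q,Q'$ of $X,Y$ of the same height, put $w=\mathrm{wt}(\Psi(Q)-\Psi(Q'))/\beta$. In a normal execution, their side lengths differ by at most $w$, and $w\ge\lambda$ unless they are equal.

A *link* is an increasing partial map $A:Q\to Q'$ that preserves sides and symbols and that, on each node of $Q$, is either undefined or maps it to a node. Let $u(A)$ count the positions outside its domain. Let $\mathrm{disp}(A)$ be the largest change in a position's offset from the start of its side.

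**Lemma 6.3.** *In a normal execution there is a link with $u(A)+\lambda\,\mathrm{disp}(A)\le w$.*

*Proof.* We use induction on the height. For equal pieces take the identity. At height 0, or if some window slot is not good, the empty map suffices.

Otherwise, for each class of $Q$ take the least $\tau$ whose slot is active and good. Assign the $\tau$-core to the ribbon selected in that slot, and *abandon* the other bridges of the class. If there is no such $\tau$, abandon the whole class.

We charge the abandoned bridges as follows.

- If $\tau>1$, the slot $\tau/2$ is not good. It contributes at least $(\tau/2)\log n$ to $w$, while fewer than $2\tau$ bridges are abandoned.
- If no active slot is good, the largest active slot pays in the same way, because the class has fewer than six times its parameter in bridges.
- Classes without an active slot have at most two bridges each. The Karp–Rabin coordinates pay for them.

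The assigned cores are disjoint. For different pairs of blocks this follows as in Lemma 6.2. For the same pair it holds because ranks are monotone along nested nodes. Assign every other position to the selected window of its block.

This partitions $Q$ into at most $b^3$ intervals, each with one *owner*. Both parentheses of a node that is not abandoned have the same owner, since nodes do not cross.

Take the inductive link of each owner. Let $D$ be the maximum, over owners, of the link's displacement plus the difference between the offsets of the two selected children. Discard the abandoned bridges. Also discard all positions within $2D$ of an end of their interval, together with their mates. This second step discards at most $\lambda D$ positions. Map every remaining position by its owner's link.

Positions from different intervals keep their order, so the result is a link with displacement at most $D$. Each owner's slot contributes to $w$ at least $\log n$ times the sum of its own value of $w$ and $\lambda$ times its offset difference. These contributions pay for the inductive values of $u$ and for $2\lambda D$. ∎

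If a link maps a singleton into a node of $Q'$, the other parenthesis of that node is outside the image. This is because an opening singleton never precedes a closing singleton. So we may discard $O(w)$ further pairs and assume that singletons map to singletons. The link then misses $O(w)$ positions of each piece.

*Proof of Theorem 1.2.* At height $H$ a link is an alignment of cost $O(w)$. By Lemmas 6.2 and 6.3,
$$\Omega(\beta)\,\mathrm{ted}(F,G)\le\mathbb E\,\mathrm{wt}(\Phi(X)-\Phi(Y))\le b^{O(1)}\,\mathrm{ted}(F,G).$$
Replace each coordinate by the indicator vector of its value, and concatenate over all random choices, weighted by their probabilities. The resulting $\ell_1$ distance is twice the middle expression. ∎

### 6.4 Reduction to the main lemma

Fix an optimal alignment $B$. A position $x$ of $X$ is *intact* if $B$ maps $x-1,x,x+1$ to consecutive positions with the same symbols. Here we set $B(0)=0$ and $B(|X|+1)=|Y|+1$. Positions of $Y$ are treated symmetrically.

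**Lemma 6.4 (Main Lemma).** *Consider a normal execution that reaches step 2 of RECOVER. If $x$ is not intact, then every rule in $\Gamma_X(x)$ is collected. The same holds for $Y$.*

*Proof of Theorem 1.1 assuming Lemma 6.4.* By Lemma 6.2 and Markov's inequality, we can choose a power of two $K_0=kb^{O(1)}$ so that step 1 outputs LARGE with probability at most $1/10$ when $\mathrm{ted}(F,G)\le k$.

Suppose a normal execution reaches step 2. Every alignment allowed in step 5 pairs the opaque phrases in order. Extending it by the identity inside them gives an alignment of $X,Y$ of the same cost.

Conversely, take an opaque phrase of $X$. Its rule belongs to $\Gamma_X(x)$ for every $x$ in it or in the $R$ phrases on either side. All these positions are therefore intact. By Lemma 3.1, $B$ maps the phrase onto a phrase of $Y$ with the same name.

The symmetric statement holds for $Y$. Opaque phrases are exactly the maximal phrases with unknown rules, so $B$ pairs the opaque phrases of the two strings. Hence $B$ induces an alignment allowed in step 5, and that step computes the exact distance.

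Use $O(\log n)$ independent copies and return any answer other than LARGE, if one exists. The error probability is at most $1/n$, and the total size is $kb^{O(1)}$. ∎

## 7 Proof of Lemma 6.4

Fix a position $x$ that is not intact.

### 7.1 The chain of pieces

We construct pairs $(Q_i,Q'_i)$ with $x\in Q_i$, starting from $(Q_H,Q'_H)=(X,Y)$. Let $S_i$ be the side containing $x$. Let $w_i$ and $A_i$ be as in Section 6.3.

If $Q_i\ne Q'_i$, let $\tau_i$ be the power of two in $(w_i,2w_i]$, and write $\mu_i$ for $\mu_{\tau_i}$ in $Q_i$. The watermarks for $\tau_i$ differ, so $\mathrm{Pay}_{\tau_i}(Q_i)$ is collected.

Call a position $y$ *exposed* at height $i$ if some filter, of order $m$, has $\omega(y)=1$ in $Q_i$ and some $J\ni y$ satisfies
$$\mu_i(J)\ge1,\qquad z_m+\delta_\omega(J)\le b\,\mu_i(J)/2.$$
By (F1), $\Gamma_{Q_i}(y)$ is then collected. Every fence position and block end is exposed, using the filter of order 0.

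Stop the chain if the pieces are equal or $x$ is exposed. Otherwise $i>0$. All window slots are good, since otherwise $\tau_i\ge3b^i$ and $J=S_i$ would expose $x$. Continue as follows.

- If $x$ lies in the $(2\tau_i+1)$-core of a class, pass to the selected children of that class's slot for $\tau_i$. This slot is active. It is good because $w_i<\tau_i$.
- Otherwise pass to the selected windows of the block of $x$.

The chain has three properties.

- **(C1)** We have $w_i\ge w_{i-1}\log n$, and the offsets of the two selected children differ by at most $w_i$.
- **(C2)** If $x\in J\subseteq S_i$ and $\mu_i(J)<\tau_i$, then $J\subseteq S_{i-1}$. If also $Q_{i-1}$ is a window, every parenthesis of a bridge of $Q_i$ in $J$ is a fence position.
- **(C3)** If $Q_{i-1}$ is a ribbon, an interval containing $x$ and an end of $S_{i-1}$ has $\mu_i\ge\tau_i$.

Property (C1) follows from Section 6.1. For (C3), the interval passes the bridges of depths $\tau_i+1,\dots,2\tau_i$. This also proves (C2) for ribbons. For windows, $J$ contains no block end. To reach a bridge of depth greater than $4\tau_i$, it would have to pass $2\tau_i$ fence positions.

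Suppose the chain stops because $x$ is exposed. At each higher height $j$, the side $S_{j-1}$ contains a block end or fence position $p\le x$ of $Q_j$. Then
$$\Gamma_{Q_j}(x)\subseteq\Gamma_{Q_{j-1}}(x)\cup\Gamma_{Q_j}(p).$$
So $\Gamma_X(x)$ is collected, as required.

From now on, assume that $x$ is never exposed and that the chain ends with equal pieces at height $i_*$. We derive a contradiction. Set $w_{i_*}=\tau_{i_*}=0$ and $\mu_{i_*}\equiv0$. Let $o$ be the translation from $S_{i_*}$ to its copy in $Y$. By (C1), $A_i$ moves every position in its domain in $S_i$ by $o+O(w_i)$.

### 7.2 An exchange argument

A position is *bad* if $B$ leaves it unmatched or matches it to a different symbol. Indices outside $Y$ also count as bad. Let $\mathrm{bad}(J)$ count the bad positions in $J$ and in $J+o$.

A *cut* is a pair of gaps, one in each string. A matched pair of positions *crosses* the cut if they lie on opposite sides of their respective gaps. Let $\chi(y)$ count the pairs of $B$ crossing $(y,y+o)$, and let $\chi(\partial J)$ be the sum over the two end gaps. Monotonicity of $B$ gives two facts.

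- **(B1)** The value $\chi(y)$ is the absolute difference between the numbers of matched positions up to $y$ in $X$ and up to $y+o$ in $Y$. It changes by at most 1 between adjacent gaps, and by at most $\mathrm{bad}(J)$ within $J$.
- **(B2)** At both gaps next to a matched position $y$, we have $\chi\le|B(y)-y-o|$. If $y\in J$ and $B(y)$ is within distance $a$ of $J+o$, then $|B(y)-y-o|=O(\mathrm{bad}(J)+\chi(\partial J)+a)$.

**Lemma 7.1 (Exchange).** *Let $U\subseteq X$ and $U'\subseteq Y$ each consist of one or two intervals, paired in order. Let $A$ be a label-preserving alignment of nodes within $U,U'$ that respects this pairing. In one pair of intervals choose two cuts, delimiting $J$ and $J'$. In the other pair, if present, choose one cut. Assume that $A$ crosses none of the cuts.*

*Call a node* covered *if $A$ matches it, and* stray *if it has a parenthesis in $U\cup U'$ but is not covered. Suppose $t$ node pairs of $B$ cross a cut or involve a stray node. Then $O(t)$ covered nodes with a parenthesis in $J$ or $J'$ are bad.*

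*Proof.* Remove these $t$ pairs from $B$ to obtain $B_0$. This raises the cost by at most $2t$. A covered node *escapes* if $B_0$ matches it to a node outside $U\cup U'$.

Let $B_1$ consist of $A$ and the pairs of $B_0$ lying entirely outside $U\cup U'$. It is an alignment, because every pair of intervals contains a cut that none of these pairs crosses. Since $B_1$ costs at least as much as $B$, the following holds, with all counts taken in $B_0$:
$$\#\{\text{unmatched covered nodes}\}+\#\{\text{relabeled pairs with a covered node}\}-\#\{\text{escaping nodes}\}\le2t.$$

The cuts divide the intervals into segments. Each segment has at most one *free* end, meaning an end that is not a cut, and $J,J'$ have none. The *type* of a covered node is the pair of segments containing its parentheses. The alignment $A$ preserves types, so each type has equally many covered nodes in the two strings.

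Suppose $q>0$ nodes of $X$ of some type escape. Each of their parentheses leaves through the free end of its segment. By monotonicity, the corresponding segments of $Y$ can be matched only from those same segments of $X$. So no node of this type escapes from $Y$, and at least $q$ are unmatched in $Y$. The symmetric statement also holds.

Thus, within each type, the unmatched nodes pay for the escaping nodes. Types involving $J$ or $J'$ have no escaping nodes. Their unmatched nodes, together with the relabeled pairs, therefore number at most $2t$. ∎

Call a position of a piece *outward* if its mate does not lie in the same side. In a ribbon, the outward positions are the spine parentheses. Links map outward positions to outward positions, and other positions to other positions.

In the next lemma, $\chi$ and $\mathrm{bad}$ on each side are taken with a translation that agrees with $A_i$ on that side up to $O(w_i)$. We write $o$ for the translation on the side of $J$.

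**Lemma 7.2.** *Let $J$ be an interval in a side of $Q_i$.*

**(a)** *If $Q_i$ is a ribbon and $y$ is a gap of the other side, then $\mathrm{bad}(J)=O(w_i+\chi(\partial J)+\chi(y))$.*

**(b)** *Let $e$ count the outward positions of $J$ and $J+o$ matched by $B$. The number of bad positions there that are not outward is $O(w_i+\chi(\partial J)+e)$. In particular, if $J$ has $e'$ outward positions, then $\mathrm{bad}(J)=O(w_i+\chi(\partial J)+e')$.*

*Proof.* Every gap $y$ of a side has a cut, within $O(w_i)$ of its translate, that $A_i$ does not cross. At most $\chi(y)+O(w_i)$ pairs of $B$ cross that cut.

For (a), apply Lemma 7.1 to the whole ribbons with $A=A_i$. There are $O(w_i)$ stray nodes.

For (b), let $U$ be the smallest interval containing $J$ that is closed under mates within this side. It has no outward position outside $J$. Let $U'$ be delimited by the cuts at the ends of $U$, and restrict $A_i$ to the nodes inside $U$. Apart from $O(w_i)$ exceptions, every stray node has an outward parenthesis in $J$ or $J+o$. Lemma 7.1 gives the first bound. The second follows because $J+o$ has $e'+O(w_i)$ outward positions. ∎

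### 7.3 Stages

Consider a filter $\omega$ of order $m$ and a height $i_0$ such that $\omega(x)=1$ in every $Q_j$ with $j\ge i_0$. Define
$$\Delta(J)=z_m+\max_{j\ge i_0}\|\omega1_{J\cap S_j}\|_{Q_j}.$$
Since $x$ is never exposed, every interval $J\ni x$ satisfies
$$\mu_j(J\cap S_j)\le2\Delta(J)/b\qquad(j\ge i_0).\tag{1}$$

We call $(\omega,i_0)$ a *stage* if $m\le i_0-i_*$ and one of the following holds:

- $m=0$ and $i_0=i_*$; or
- $m>0$, and there are a position $y\in S_{i_0}$ and an adjacent gap $p$ with
$$\mu_{i_0}(\langle x,y\rangle)\ge\tau_{i_0},\qquad \Delta(\langle x,y\rangle)\le L_m\,\chi(p)/2.$$

An initial stage exists. The rest of the section constructs, from any stage, another with larger $i_0$. Since $i_0\le H$, this is the desired contradiction.

Fix a stage and write $L=L_m$. Let $\mathrm{Ball}(z)=\{y:\Delta(\langle x,y\rangle)\le z\}$.

**The scale.** Let $d\ge1$ be the largest power of two such that some gap next to a position of $\mathrm{Ball}(Ld)$ has $\chi\ge d$. If there is none, then $m=0$; we call this the *default case* and put $d=1$. In all cases $z_m\le Ld$.

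Let $N$ be $\mathrm{Ball}(4Ld)$, extended by one position on each side where possible. Then $\Delta(N)\le16Ld$. By the maximality of $d$, all gaps of $N$ have $\chi\le5d$.

Let $i\ge i_0$ be the largest height with $\mu_i(N\cap S_i)\ge\tau_i$. The height $i_0$ qualifies by the definition of a stage. By (C2), $N\subseteq S_i$. By (1),
$$w_i=O(d/\ell^7),\qquad\sum_{j>i}\mu_j(N)=O(d/\ell^6).\tag{2}$$

**Claim 7.3.** *There is an interval $J\subseteq N$ with*
$$\mathrm{bad}(J)\ge d/2,\qquad\chi(\partial J)=O(\mathrm{bad}(J)/\ell).$$

*Proof.* In the default case take $J=\{x-1,x,x+1\}$. These positions exist because the ends of $X$ are exposed. All their gaps have $\chi=0$, and $\mathrm{bad}(J)\ge1$ because $x$ is not intact.

Otherwise start at a gap witnessing $d$. Extend in each direction until reaching a gap with $\chi\le d/\ell$ or an end of $N$. Every position of the resulting interval $J$ is next to a gap with $\chi>d/\ell$. Call $J$ *short* if both ends have $\chi\le d/\ell$, and *long* otherwise. For short $J$, the claim follows from (B1).

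If $N$ contains an end of $X$, then $i=H$, and $\chi=O(w_i)\le d/\ell$ at that end. So a long $J$ contains a position outside $\mathrm{Ball}(4Ld)$, as well as one in $\mathrm{Ball}(Ld)$. Hence
$$\gamma(J)\ge3Ld.\tag{3}$$
Restrict $A_i^{-1}B$ to a self-map $\sigma$ of $J$. Its defect is $O(\mathrm{bad}(J)+d)$. It has no fixed point, by (B2) and (2). Lemma 3.2 gives $\mathrm{bad}(J)=\Omega(Ld/\ell)=\Omega(\ell^2d)$, while $\chi(\partial J)\le10d$. ∎

By Lemma 7.2(b), $J$ has $\Omega(d)$ outward positions. Consider a singleton of $Q_i$ in $N$. At the height where the chain separates it from its mate, it is a parenthesis of a bridge and the chain passes to a window. By (C2), it is a fence position at that height. By (2), there are only $O(d/\ell^6)$ such positions.

Therefore **$Q_i$ is a ribbon, and $J$ contains a spine parenthesis.** Let $r$ be the rank of its spine and $T_i$ its other side. Let $o_T$ be the translation between the starts of $T_i$ and the corresponding side of $Q'_i$. We write $\chi_T$ and $\mathrm{bad}_T$ when using $o_T$. Lemma 7.2(a) gives
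$$\chi_T(y)=\Omega(\mathrm{bad}(J))\quad\text{for every gap }y\text{ of }T_i.\tag{4}$$

Let $j_0>i$ be the least height with $T_i\subseteq S_{j_0}$. For $i\le j<j_0$, the piece $Q_j$ is a ribbon of rank $r$ whose other side $T_j$ contains $T_i$. We call a spine node's parenthesis in $S_j$ *near* and its parenthesis in $T_j$ *far*.

**Claim 7.4.** *For $i\le j<j_0$, every pair of $B$ between $Q_j$ and $Q'_j$ joins corresponding sides. Consequently, it joins two spine parentheses or two non-spine parentheses.*

*Proof.* It suffices to consider $j=j_0-1$. Let $I$ be the interval of the outermost node of this ribbon, so $2^r\le|I|\le2^{r+1}$.

Since $i<H$, the interval $N\subseteq I$ contains a position outside $\mathrm{Ball}(4Ld)$. Hence $Ld\le\ell|I|$ and $\Delta(I)\le2\ell|I|$. The maximality of $d$ gives $\chi(\partial I)=O(|I|/\ell)$. The interval $I$ contains a block end of $Q_{j_0}$, so (1) gives $w_{j_0}=O(|I|/\ell)$. It has no outward position in $Q_{j_0}$, so Lemma 7.2(b) gives $\mathrm{bad}(I)=O(|I|/\ell)$.

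Each side of $Q'_j$ is within $O(w_{j_0})$ of the $o$-translate of the corresponding side of $Q_j$. By (B2), a pair of $B$ between these ribbons deviates from $o$ by $O(|I|/\ell)$. A pair joining opposite sides would deviate by at least $2^r-O(w_{j_0})$, which is larger.

The last assertion follows because ribbons are closed under mates. ∎

### 7.4 The next filter retains $x$

For a spine node with near parenthesis in $J$ and far parenthesis $y$, define
$$\varphi=\begin{cases}|B(y)-y-o_T|&\text{if the node is matched},\\ \chi_T(y)&\text{otherwise}.\end{cases}$$
Let $v_0$ be a node maximizing $\varphi$, and let $f$ be the maximum. By (B2) and (4), $f=\Omega(\mathrm{bad}(J))$.

Let $f'$ be the largest power of two at most $\max(1/2,f/(4\ell))$. Put $d'=\max(1,d/\ell^3)$ and $z=16Ld$. Let $\omega'$ be the $(\kappa_{r,f'},d',z)$-refinement of $\omega$. These parameters define a filter of order $m+1$.

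In every $Q_j$ with $j\ge i$, the $r$-positions of $N$ are exactly the near spine parentheses, and the distances between their mates are the same. So $\kappa=\kappa_{r,f'}(N)$ does not depend on $j$.

**Claim 7.5.** *We have $\kappa\ge d'$. Hence $\omega'(x)=1$ in every $Q_j$ with $j\ge i$.*

*Proof.* A self-map of defect zero is the identity, and it pays penalty 1 at a spine parenthesis. So $\kappa\ge1$. Suppose now that $d>\ell^3$ and $\kappa<d/\ell^3$. Let $\sigma_0$ attain $\kappa$. It moves every position by at most $\kappa$.

*Few spine nodes are matched.* Call a near spine parenthesis *clean* if its orbit under $\sigma_0$ is defined for $17\ell$ steps in both directions, with penalty less than 1 at every step. All but $O(\ell\kappa)=O(d/\ell^2)$ of those in $N$ are clean.

Consider a spine parenthesis $y\in J$ matched by $B$. With $O(\chi(\partial J)+w_i)$ exceptions, $y'=A_i^{-1}B(y)$ is defined and lies in $J$. By Claim 7.4 it is a spine parenthesis. By (B2), (2) and the choice of $f$,
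$$|y'-y|\ge d/(2\ell),\qquad|\mathrm{mate}(y')-\mathrm{mate}(y)|\le2f.$$

If $y$ were clean, follow its orbit in the direction of $y'$. Each step moves the mate by more than $f'>f/(8\ell)$. Since spine nodes are nested, the orbit passes $y'$ within $17\ell$ steps. This would give $|y'-y|\le17\ell\kappa<d/(2\ell)$. So $y$ is not clean.

By Claim 7.4, a matched spine parenthesis in $J+o$ comes from a spine parenthesis in $J$, with at most $\chi(\partial J)$ exceptions. Together with Lemma 7.2(b), this gives the following bound for $J$ and $J+o$:
$$\#\{\text{matched spine positions}\}+\#\{\text{bad non-spine positions}\}=O(\chi(\partial J)+d/\ell^2).\tag{5}$$

*The short case.* Let $J_1$ be the part of $J$ before its starting gap. By (B1), the numbers of matched positions in $J_1$ and $J_1+o$ differ by at least $d/2$. The link $A_i$ shows that their numbers of non-spine positions differ by $O(w_i)$. Thus (5) gives $d/2=O(d/\ell)$, a contradiction.

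*The long case.* Delete the spine parentheses from $J$, and parse the resulting string $J^\circ$ with the same randomness. By Claim 7.4 and (5), the map $\sigma$ from Claim 7.3 induces a self-map of $J^\circ$ with defect $O(d)$ and no fixed point. Hence $\gamma(J^\circ)=O(\ell d)$.

The map $\sigma_0$ has at most $\kappa$ maximal intervals without fixed points. By Lemma 3.2, their values of $\gamma$ sum to at most $\ell\kappa$. It also fixes at most $\kappa$ spine parentheses. Removing these intervals and parentheses from $J$ leaves at most $2\kappa+1$ intervals, each a substring of $J^\circ$. Lemma 3.2 now gives $\gamma(J)=O(\ell d)$, contradicting (3).

Thus $\kappa\ge d'$. Since $\delta_\omega(N)\le\Delta(N)\le z$, the last assertion follows from (F1). ∎

### 7.5 The next stage

Let $j>i$ be least such that either $j=j_0$, or $T_j$ has a gap with $\chi_T\le\ell^2w_j$. Then
$$f>\ell^2w_{j-1}.\tag{6}$$
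For $j-1=i$ this follows from (2) and (4). Otherwise it follows from the minimality of $j$, because $f$ is at least the value of $\chi_T$ at a gap of $T_i$.

Every interval $I\subseteq S_{j-1}$ satisfies
$$\mathrm{bad}(I)=O(\ell^2w_j+\chi(\partial I)).\tag{7}$$
If $j<j_0$, this is Lemma 7.2(a). If $j=j_0$, it is Lemma 7.2(b), since $I$ has no outward position in $Q_j$. Applying (7) to $J$ and using Claim 7.3 gives
$$d+\chi(\partial J)=O(\ell^2w_j).\tag{8}$$

**Claim 7.6.** *In one direction along the spine of $Q_{j-1}$, starting at $v_0$, every matched node has a far parenthesis $y$ with $|B(y)-y-o_T|>f/\ell$.*

*Proof.* Otherwise there are violating nodes on both sides of $v_0$. Let $I$ be the interval between their far parentheses. By (B2), $\chi_T(\partial I)\le2f/\ell$. Claim 7.3 and the bound $f=\Omega(\mathrm{bad}(J))$ give $\chi(\partial J)=O(f/\ell)$.

Apply Lemma 7.2(a) in $Q_{j-1}$ to $I$ and an end gap of $J$. With (6), this gives $\mathrm{bad}_T(I)=O(f/\ell)$. By (B1) and (B2), the value of $\varphi$ at $v_0$ is then $O(f/\ell)$. But that value is $f>0$. ∎

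Let $M$ run from the near parenthesis of $v_0$ to the end of $S_{j-1}$ in this direction. Let $y$ be that end position and $p$ the end gap next to it. Put
$$E=\ell^2w_j+\chi(p).$$
By (7) and (8), $\mathrm{bad}(M\cup J)=O(E)$. By (B1), all gaps of $M$ have $\chi=O(E)$.

Thus $A_{j-1}^{-1}B$ restricts to a self-map $\sigma_1$ of $M$ with defect $O(E)$. By Claim 7.4, it preserves the property of being an $r$-position. By Claim 7.6 and (6), it moves the mate of each $r$-position by an integer greater than $f/(2\ell)$. That integer is at least $2f'$, so **$\sigma_1$ pays no penalty.**

**Claim 7.7.** *In every piece of the chain of height at least $j$, we have $\|\omega'1_M\|=O(\ell^3LE)$.*

*Proof.* By (F2), the support of $\omega'$ in $M$ is covered by intervals $I$ with $\kappa_{r,f'}(I)>d'/2$ and $\|\omega1_I\|\le3z$. Those not contained in $M$ contain an end of $M$. Two of them cover the contribution of all, which is therefore at most $6z$.

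For $I\subseteq M$, restrict $\sigma_1$ to a self-map of $I$. It pays no penalty, so one of two cases holds.

1. More than $d'/4$ positions of $I$ are outside the domain of $\sigma_1$. A minimal subcover of these intervals has $O(E/d')$ members. They contribute $O(zE/d')$.
2. More than $d'/4$ positions of $I$ are mapped outside $I$. One of them moves by more than $d'/8$. So $I$ meets a maximal interval without fixed points of $\sigma_1$ whose defect exceeds $d'/8$.

There are $O(E/d')$ maximal intervals of the kind in case 2. By Lemma 3.2, their values of $\gamma$ sum to $O(\ell E)$. The union of the intervals in case 2 is covered by these maximal intervals together with two further intervals $I$ for each.

The total is $O(z+\ell E+zE/d')$. Now use $z=16Ld$, $z/d'\le16\ell^3L$ and (8). ∎

Define $\Delta'$ from the filter $\omega'$ and the height $j$. Claim 7.5 makes (1) valid for $\Delta'$. Since $\langle x,y\rangle\subseteq N\cup M$, Claim 7.7 and (C3) give
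$$\Delta'(\langle x,y\rangle)=O(\ell^3LE),\qquad\mu_j(\langle x,y\rangle)\ge\tau_j.$$

If $\chi(p)\le\ell^2w_j$, then (1) gives $\tau_j=O(\ell^5Lw_j/b)<w_j$, which is false. Hence $E\le2\chi(p)$, and
$$\Delta'(\langle x,y\rangle)\le\ell^4L\,\chi(p)/2=L_{m+1}\,\chi(p)/2.$$
So $(\omega',j)$ is a stage with $j>i_0$. This completes the contradiction. The argument for $Y$ is symmetric, and Lemma 6.4 follows. ∎

## 8 Constraints on the parameters

The parameters serve the following purposes.

- The factor $\ell$ dominates the polylogarithmic losses in Lemmas 3.2 and 6.2, and the factor $O(H)$ in Lemma 6.1.
- The ratio $L_{m+1}/L_m=\ell^4$ pays for one refinement, both in Lemma 6.1 and in Claim 7.7.
- The inequality $b\ge\ell^7L_H$ gives (2) and the final step of Section 7.5. Since $H=O(\log n/\log b)$, it is this constraint that determines $\log b=\Theta(\sqrt{\log n\log\log n})$.
- The weight $\lambda$ pays for the boundaries at which links are joined.
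- The weight $\beta$ exceeds the payload size per unit of scale. Changes of watermark therefore cost only a constant factor per height.

Powers of $b$ enter the recurrence of Lemma 6.2 only additively. The final overhead is therefore $b^{O(1)}=2^{O(\sqrt{\log n\log\log n})}$.
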